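# The Infinite Cluster of Dynamical Percolation Is Unique at All Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider critical dynamical percolation on $\mathbb Z^d$. We prove that, in every dimension, there is almost surely no time at which two infinite clusters coexist, and that any infinite cluster has one end. The same holds on every unimodular quasi-transitive graph. On amenable graphs it holds for every $p$, and also for the heat-bath dynamics of the free random-cluster model with $q\ge1$. The proof improves the exponent $1/2$ in the Aizenman–Kesten–Newman two-arm bound by an absolute constant. We also show that connection events on arbitrary finite graphs are noise sensitive exactly when their largest influence tends to zero, and we estimate their Fourier weight at every scale.

## 1 Introduction

### 1.1 General background

Let $G$ be an infinite, connected, locally finite graph. We call its edges (in bond percolation) or its vertices (in site percolation) *bits*. In dynamical percolation, each bit is resampled at rate one, and is then open with probability $p$. The set $\omega_t$ of open bits is a stationary process with Bernoulli marginals. The model was introduced by Häggström, Peres and Steif [HPS], and independently by Benjamini.

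At criticality, a property that holds almost surely at each fixed time may fail at exceptional times. Infinite clusters appear at such times on the triangular lattice [SS] and on $\mathbb Z^2$. The latter result is due to Garban, Pete and Schramm [GPS], and rests on their sharp estimates for the Fourier spectrum of crossing events. For bond percolation in dimensions $d\ge11$ there are no such times, by [HPS] and the mean-field behaviour of the percolation probability [HS, BA, FH]. It is now known in all dimensions that there is no infinite cluster at a fixed time [KN, Go, OA]. As the plane shows, this does not rule out exceptional times, and they are expected in dimension three.

How many infinite clusters can be present at once? At a fixed time, on an amenable transitive graph, there is at most one [AKN, BK]. Peres and Steif [PS] proved uniqueness at all times on $\mathbb Z^d$ for $p>p_c$. They also constructed trees that have several infinite clusters at exceptional times. At $p_c$, two infinite clusters were excluded on the triangular lattice in [SS] and on $\mathbb Z^2$ in [GPS, Section 9]. Both proofs use planar four-arm estimates. To our knowledge, the critical case was open for $3\le d\le10$.

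### 1.2 The main result

**Theorem 1.1.** *Let $G$ be quasi-transitive and let $0<p<1$. Let $(\omega_t)$ be one of the following processes.*

- (a) *Site or bond dynamical percolation at $p=p_c$, where $G$ is unimodular.*
- (b) *Site or bond dynamical percolation at any $p$, where $G$ is amenable.*
- (c) *The stationary heat-bath dynamics of the free random-cluster model with any $p$ and any $q\ge1$, where $G$ is amenable.*

*Almost surely, for every time $t$ and every finite set $B$ of bits, $\omega_t\setminus B$ has at most one infinite cluster.*

Thus at every time there is at most one infinite cluster, and if it exists it has one end. Case (a) includes every Cayley graph with $p_c<1$. By [GPS], "at most one" cannot be replaced by "none". The process in (c) is defined in Section 6.2.

In the plane, the times at which the origin percolates form a fractal. Connections between two vertices behave differently.

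**Corollary 1.2.** *In each of the three cases, almost surely, for all vertices $x,y$, the indicator of $\{x\leftrightarrow y\}$ changes value only finitely often in each bounded time interval.*

Theorem 1.1 has a quantitative form. Let $\mathcal A_L(e)$ be the event that the bit $e$ touches two distinct clusters of $\omega\setminus\{e\}$, each containing at least $L$ open bits.

**Theorem 1.3.** *There is an absolute constant $c>0$ such that, in each of the three cases,*
$$\mathbb P[\omega_0\in\mathcal A_L(e)]\le CL^{-1/2-c},\qquad \mathbb P\big[\exists t\in[0,1]:\ \omega_t\in\mathcal A_L(e)\big]\le CL^{-c}$$
*for all $L\ge1$ and all $e$. Here $C$ depends only on $G$, $p$ and $q$.*

For Bernoulli percolation, the first bound with $c=0$ is the two-ghost inequality of Hutchcroft [Hu], which builds on [AKN]. See [TN] for a site version, and [Ce] for bounds in terms of distance on $\mathbb Z^d$.

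The exponent $1/2$ is exactly borderline for the dynamics. General arguments only guarantee that a cluster of size $L$ survives for a time of order $L^{-1/2}$. An event with that lifetime and with probability $L^{-1/2}$ could occur at every scale during one unit of time.

### 1.3 An inequality for pivotals

We treat site and bond percolation together. A *network* consists of a set of *nodes* and a family $E$ of *switches*, each of which is a finite set of nodes. An open switch connects all its nodes, and *clusters* are the resulting classes of nodes. For bond percolation, the switches are the edges. For site percolation, the nodes are the edges of the graph, and the switch of a site consists of the edges incident to it.

Let $T$ be a set of nodes, called *terminals*. A switch $e$ is *pivotal* if it meets at least two clusters of $\omega\setminus\{e\}$ that contain terminals. Equivalently, flipping $e$ changes the partition induced on $T$.

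**Theorem 1.4.** *There are absolute constants $a<1/2$ and $K$ with the following property. In a finite network, let each switch $e$ be open independently with probability $p_e$, and put $v_e=\min(p_e,1-p_e)$. Then, for all $T$ and all $F\subseteq E$,*
$$\sum_{e\in F}v_e\,\mathbb P[e\text{ is pivotal}]\le K\Big(\sum_{e\in F}v_e\Big)^{a}|T|^{1-a}.$$

Square-root bounds of this kind go back to Moore and Shannon [MS] for two terminals, and to [AKN] for a positive density of terminals. For the dynamical results we need the version of Theorem 1.4 for invariant random environments on infinite graphs, which is Theorem 5.1.

### 1.4 Applications to noise sensitivity

Fix $p\in(0,1)$. A *connection function with $N$ terminals* is a $\pm1$-valued function $f$ of the partition induced on $N$ nodes of a finite network. The $\pm1$ indicator of a crossing between two sets is an example with $N=2$.

Let $I_e$ be the probability that flipping $e$ changes $f$. Let $\mathscr S$ be the spectral sample of $f$, so that $\mathbb P[\mathscr S=S]=\hat f(S)^2$ in the $p$-biased orthonormal Fourier basis. A sequence of functions is *noise sensitive* if $\mathbb P[0<|\mathscr S|\le k]\to0$ for every $k$. This is equivalent to asymptotic decorrelation under any fixed amount of noise.

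Benjamini, Kalai and Schramm [BKS] proved that increasing functions are noise sensitive exactly when $\sum_eI_e^2\to0$. The majority function shows that $\max_eI_e\to0$ is not enough in general. For connection functions it is enough.

**Theorem 1.5.** *Let $f$ be a connection function with $N$ terminals, let $0<\delta\le1$, and put $J_\delta=\{e:I_e\ge\delta\}$. Then $|J_\delta|\le CN\delta^{-2}$, and*
$$\mathbb P\big[|\mathscr S|\le k,\ \mathscr S\not\subseteq J_\delta\big]\le C^kN\delta^{c}\qquad(k\ge1),$$
*where $c,C>0$ depend only on $p$.*

**Corollary 1.6.** *A sequence of increasing connection functions with boundedly many terminals, on arbitrary finite networks, is noise sensitive if and only if $\max_eI_e\to0$.*

The exponential dependence on $k$ is necessary, as one sees at $p=1/2$ by joining two terminals by $2^k$ disjoint paths of length $k$.

The same principle applies at every frequency. Let $R$ contain each switch independently with probability $\epsilon$, and put
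$$I^*_\epsilon=\max_{e\in R}\ \mathbb P\big[\text{flipping $e$ changes }f\ \big|\ R,\ \omega\setminus R\big],$$
with $I_\epsilon^*=0$ if $R$ is empty.

**Theorem 1.7.** *For every increasing connection function with $N$ terminals and every $\epsilon\in(0,1)$,*
$$c\,\mathbb E\big[(I^*_\epsilon)^2\big]\ \le\ \mathbb E\big[\epsilon|\mathscr S|(1-\epsilon)^{|\mathscr S|-1}\big]\ \le\ CN\,\mathbb E\big[(I^*_\epsilon)^{c}\big],$$
*where $c,C>0$ depend only on $p$.*

The middle term is a smoothed version of the probability that $|\mathscr S|$ is of order $1/\epsilon$. So the spectrum has substantial weight at that scale exactly when, with substantial probability, the noise contains an individually influential bit.

In the plane, [GPS] and [TV] go further and locate the noise threshold. The same has been done for hierarchical lattices [ABMT]. We do not locate it in dimension three, and we do not decide whether exceptional times exist there.

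### 1.5 Outline of the proof

Add random terminals, called *ghosts*, with density $h$. Call a switch *active* if it is pivotal for the enlarged terminal set. By the argument of [AKN], the density of active switches is $O(\sqrt h)$. Section 3 shows that this bound cannot be sharp at all scales: for some $h$ in a bounded range, it improves by any prescribed constant factor.

To turn this into a power of $h$, delete a fraction $\theta$ of the switches at random, with $\theta$ a small multiple of $\sqrt h$. If a pivotal switch is still active afterwards, it belongs to a small set that can be recognized without looking at the deleted switches. We condition on everything except the deleted switches in that set, and apply the desired inequality to the smaller network that remains. The idea of probing with a sparse random set of bits is borrowed from [GPS].

Most pivotals that lose their activity do so while they are in series with many other switches. Section 4 shows that this is rare. Section 5 combines these estimates into a self-improving inequality.

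Section 6 bounds the rate at which a switch stops being active under the dynamics, and proves Theorems 1.1 and 1.3. Section 7 treats noise sensitivity.

## 2 Some basics

### 2.1 Environments and ghosts

We add to each switch $e$ a *private node* $z_e$, which belongs to no other switch. This does not affect connections between the original nodes. We write $C_x$ for the cluster of a node $x$, and $C_e$ for the cluster of $z_e$.

The arguments are carried out in two settings at once.

- In the *finite* setting, the network is finite. The symbols $\mathbf E\sum$ and $\mathbf E\#$ denote the expectation of a sum and of a count.
- In the *periodic* setting, the network describes site or bond percolation on a unimodular quasi-transitive graph. All random objects are jointly invariant in law under its automorphisms. The symbols $\mathbf E\sum$ and $\mathbf E\#$ denote densities, defined as follows.

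The mass-transport principle [BLPS] gives representatives $e_i$ of the finitely many orbits of switches, and weights $\rho_i>0$, such that
$$\sum_i\rho_i\sum_f\Psi(e_i,f)=\sum_i\rho_i\sum_f\Psi(f,e_i)$$
for every diagonally invariant $\Psi\ge0$. We put $\mathbf E\sum_eX_e=\sum_i\rho_i\,\mathbb EX_{e_i}$. A sum over tuples of switches, or over finite clusters, is evaluated by spreading each term equivariantly over finitely many switches. By mass transport, the result does not depend on how the terms are spread. Double counting is therefore valid for nonnegative or absolutely summable terms.

An *environment* is a random triple $(F,O,T)$ of sets of switches, with $F\cap O=\emptyset$. The switches in $F$ are *free*, those in $O$ are always open, and the others are always closed. The terminals are the private nodes of the switches in $T$. Put
$$n=\mathbf E\#F,\qquad N=\mathbf E\#T.$$
At parameter $p$, the free switches are open independently with probability $p$, given the environment. **We always assume that all clusters are almost surely finite at the parameter considered.**

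The *mass* $|C|$ of a cluster is the number of free switches whose private node lies in $C$. Thus
$$\mathbf E\sum_{C:\,|C|\ge1}\varphi(C)=\mathbf E\sum_{e\in F}\frac{\varphi(C_e)}{|C_e|}.\tag{2.1}$$

Given $h\in(0,1]$, mark each free switch independently with probability $h$. The *ghosts* are the terminals and the private nodes of the marked switches. A cluster is *green* if it contains a ghost. Let $\mathcal K$ be the union of the green clusters.

A free switch $e$ is *active* if it meets at least two green clusters of $\omega\setminus\{e\}$. Every free pivotal switch is active. For active $e$, let $b_e$ be the number of open free switches $f$ such that $e$ is not active in $\omega\setminus\{f\}$. For other $e$, put $b_e=0$. Neither the activity of $e$ nor $b_e$ depends on the state of $e$.

In Sections 2–4 we take $p\in[\lambda,1-\lambda]$, and constants depend only on $\lambda$. Sums over $M$ run over $1,2,4,\dots$.

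### 2.2 Exploring one cluster

For a free switch $e$, put $\chi_e=1/p$ if $e$ is open and $\chi_e=-1/(1-p)$ if it is closed. For a function $Z$ of the configuration, we have the *flip identity*
$$\mathbb E[\chi_eZ(\omega)]=\mathbb E[Z(\omega\cup\{e\})-Z(\omega\setminus\{e\})].\tag{2.2}$$
The *score* $S(C)$ of a cluster is the sum of $\chi_e$ over the free switches that meet $C$.

**Lemma 2.1.** *Fix the environment, a node $x$ and an integer $M\ge1$.*

(i) *For $1\le k\le6$, we have $\mathbb E_p[|S(C_x)|^k;\ |C_x|<2M]\le CM^{k/2}$.*

(ii) *If $p=(1-\theta)/2$ with $0\le\theta\le1/4$, then*
$$\mathbb P_p[M\le|C_x|<2M]\le e^{5\theta^2M}\,\mathbb P_{1/2}[M\le|C_x|<2M]^{1/2}.$$

*Proof.* Explore $C_x$ by revealing, one at a time, the free switches that meet the part already found. The outcomes can be read from an infinite sequence of independent Bernoulli trials. Let $\tau$ be the time of success number $2M$. If $|C_x|<2M$, the exploration ends before $\tau$.

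The partial sums of the score form a martingale with bounded increments.By the Burkholder–Davis–Gundy inequality, the $k$th moment of its maximum up to time $\tau$ is at most $C\,\mathbb E\tau^{k/2}\le CM^{k/2}$. This proves (i).

The event in (ii) is determined by the trials up to $\tau$. These form $2M$ independent blocks, each ending with a success. Under $\mathbb P_{1/2}$, the likelihood ratio of one block has second moment
$$\frac{2p^2}{1-2(1-p)^2}=1+\frac{2\theta^2}{1-2\theta-\theta^2}\le1+5\theta^2.$$
Now apply Cauchy–Schwarz. ∎

### 2.3 Contacts between clusters

Let $W$ be a random set of nodes which, given the environment, is independent of the states of the free switches. Let $\mathcal K_W$ be the union of the clusters meeting $W$. For a cluster $D$ disjoint from $W$, let $t_W(D)$ count the free switches that meet both $D$ and $\mathcal K_W$. For other clusters, put $t_W(D)=0$.

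Also let $\ell_M(D)$ count the free switches that meet both $D$ and some other cluster of mass at least $M$.

**Lemma 2.2.** *For every node $x$ and every integer $M\ge1$,*
$$\mathbb E\big[t_W(C_x)^6;\ |C_x|<2M\big]\le CM^3.\tag{2.3}$$
*Moreover,*
$$\mathbf E\sum_{D:\,M\le|D|<2M}\big(|S(D)|+t_W(D)+\ell_M(D)\big)^6\le CnM^2.\tag{2.4}$$

*Proof.* The first bound is the comparison of two explorations used in [AKN]. Condition on the environment, on $W$ and on $\mathcal K_W$. The free switches disjoint from $\mathcal K_W$ remain independent with parameter $p$, since changing them does not change $\mathcal K_W$.

For $x\notin\mathcal K_W$, let $S'(C_x)$ be the score computed using only these switches. Every switch counted by $t_W(C_x)$ is closed, so
$$S'(C_x)=S(C_x)+\frac{t_W(C_x)}{1-p}.\tag{2.5}$$
Lemma 2.1(i) applies to $S$. It also applies conditionally to $S'$, with the switches meeting $\mathcal K_W$ regarded as always closed. This gives (2.3).

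By (2.1), the terms $S$ and $t_W$ in (2.4) are now controlled. To treat $\ell_M$, let $W'$ contain the private node of each free switch independently with probability $1/(2M)$. Given $\omega$, a cluster $D$ with $|D|<2M$ avoids $W'$ with probability at least $1/4$. Independently of this, each other cluster of mass at least $M$ meets $W'$ with probability at least $1/3$. By Jensen's inequality,
$$\ell_M(D)^6\le4\cdot3^6\,\mathbb E\big[t_{W'}(D)^6\mid\omega,F\big].$$
Apply (2.3) to $W'$. ∎

## 3 A scale with few active switches

**Proposition 3.1.** *For every $\eta\in(0,1)$ there are $h_0>0$ and $n_0\ge1$ with the following property. Consider an environment with finite clusters at parameter $1/2$, and with $n\ge n_0N$. Then there is $h\in[h_0,1/16]$ such that*
$$\mathbf E\#\{\text{active switches}\}\le\eta\,n\sqrt h$$
*at every parameter $p=(1-\theta)/2$ with $0\le\theta\le\sqrt h$.*

*Proof.* Let $j_e$ be the number of green clusters of $\omega\setminus\{e\}$ that meet $e$. Opening $e$ lowers the number of green clusters meeting $e$ by $(j_e-1)_+$. Apply (2.2) to that number and sum over $e\in F$. We get
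$$\mathbf E\#\{\text{active switches}\}\le\mathbf E\sum_{e\in F}(j_e-1)_+=-\mathbf E\sum_{C\text{ green}}S(C).$$
In the periodic setting, the rearrangement is justified because a switch meets boundedly many clusters.

Given the environment and $\omega$, the probability that $C$ is green is at most
$$\min(1,h|C|)+(1-h)^{|C|}\,\mathbf 1\{C\text{ contains a terminal}\}.$$
Hence
$$\mathbf E\#\{\text{active switches}\}\le\mathbf E\sum_{e\in F}\min\Big(h,\frac1{|C_e|}\Big)|S(C_e)|+\mathbf E\sum_{e\in T}(1-h)^{|C_e|}|S(C_e)|.\tag{3.1}$$
By Lemma 2.1(i) and a dyadic decomposition, the second term is at most $CNh^{-1/2}$.

For the first term we may assume $n>0$. Take $h=2^{-j}$ and put
$$q_i(p)=n^{-1}\,\mathbf E\#\{e\in F:\ 2^i\le|C_e|<2^{i+1}\}.$$
These numbers sum to one. By Lemma 2.1(i) and Cauchy–Schwarz, the first term of (3.1) is at most
$$Cn\sqrt h\,\sum_{i\ge0}2^{-|i-j|/2}\,q_i(p)^{1/2}.\tag{3.2}$$
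Choose $J\ge2$, depending only on $\eta$, so that the terms with $|i-j|>J$ contribute at most $\eta n\sqrt h/3$.

If $|i-j|\le J$, then $\theta^22^i\le2^J$. Lemma 2.1(ii) and Jensen's inequality give
$$q_i(p)\le e^{5\cdot2^J}q_i(1/2)^{1/2}.$$
The windows $\{i:|i-j|\le J\}$ with $j=(2J+1)r$, $r=1,\dots,Q$, are disjoint. In one of them, $q_i(1/2)\le1/Q$ for all $i$. Fix the corresponding $j$. If $Q$ is large enough in terms of $\eta$, the remaining terms of (3.2) also contribute at most $\eta n\sqrt h/3$.

We have $h\ge h_0:=2^{-(2J+1)Q}$. Finally, choose $n_0$ so that $n\ge n_0N$ implies $CNh^{-1/2}\le\eta n\sqrt h/3$. ∎

## 4 Switches in series

**Proposition 4.1.** *For every environment and every $h\in(0,1]$,*
$$\mathbf E\sum_{e\in F}b_e(b_e-1)\le Cnh^{-1/2}.$$

*Proof.* Call a triple $(u,m,w)$ of distinct free switches a *chain* if the following hold in $\omega\setminus\{u,m,w\}$:

1. $u$ and $w$ meet $\mathcal K$, but $m$ does not;
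2. $m$ meets a cluster that meets $u$, and a cluster that meets $w$;
3. no non-green cluster meets both $u$ and $w$.

**Step 1: reduction to chains.** Suppose that $f\ne g$ are both counted by $b_e$. We claim that some ordering of $e,f,g$ is a chain.

Closing one switch changes only one cluster. So exactly two green clusters $K_1,K_2$ of $\omega\setminus\{e\}$ meet $e$. Each of $f,g$ lies in one of these clusters $K_i$, and belongs to every open path from $e\cap K_i$ to the ghosts in $\omega\setminus\{e\}$.

Take a path of distinct switches that runs from a ghost through $K_1$ to $e$, and then through $K_2$ to a ghost. Either part may be empty. This path contains $e,f,g$. Name them $u,m,w$ in their order along it.

The two end segments of the path show that $u$ and $w$ meet $\mathcal K$ after the three switches are closed. The two middle segments give condition 2. For the remaining conditions there are two cases, up to symmetry.

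- Suppose $m=e$. Then $u\subseteq K_1$ and $w\subseteq K_2$. Closing $u$ and $w$ separates every node of $e$ from the ghosts, so $m$ does not meet $\mathcal K$. No cluster meets both $u$ and $w$, because $K_1\ne K_2$.
- Suppose $u=e$. Then $m,w\subseteq K_2$. If $m$ met $\mathcal K$, then $e\cap K_2$ would be joined to a ghost without using $w$. If a cluster met both $u$ and $w$, then $e\cap K_2$ would be joined to a ghost through $w$ without using $m$. Both are impossible.

This proves the claim.

For a free switch $m$, let $P_m$ count the pairs of closed switches $(u,w)$ for which $(u,m,w)$ is a chain. Being a chain does not depend on the states of the three switches. Therefore
$$\mathbf E\sum_eb_e(b_e-1)\le C\,\mathbf E\sum_mP_m.\tag{4.1}$$

**Step 2: counting chains.** If $m$ does not meet $\mathcal K$, then flipping $m$ does not change $\mathcal K$. For a set $D$ of nodes outside $\mathcal K$, write $t(D)$ for the number of free switches meeting both $D$ and $\mathcal K$.

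Fix a free switch $m$ that does not meet $\mathcal K$. Let $D^+$ be the union of the clusters of $\omega\setminus\{m\}$ that meet $m$. Let $D_1,D_2,\dots$ be those among them that have positive mass, with $D_1$ of largest mass. There is at least one, namely $\{z_m\}$.

Both members of a pair counted by $P_m$ meet $D^+$ and $\mathcal K$, and they do not both meet $D_1$. Thus $P_m\le t(D^+)^2-t(D_1)^2$, which we write as
$$P_m\le\Big(t(D^+)^2-\sum_{i\ge1}t(D_i)^2\Big)+\sum_{i\ge2}t(D_i)^2.\tag{4.2}$$

Apply (2.2) to the sum of $t(D)^2$ over the clusters of positive mass that meet $m$, and then sum over the free $m$ not meeting $\mathcal K$. The bracket in (4.2) contributes exactly
$$\mathbf E\sum_{D\text{ non-green},\ |D|\ge1}t(D)^2\,S'(D),$$
where $S'$ is as in (2.5), with $W$ the set of ghosts. In the periodic setting the rearranged sum converges absolutely. Indeed, a switch meets boundedly many clusters, and (2.3) together with $\mathbb P[|C_x|\ge M,\ x\notin\mathcal K]\le e^{-hM}$ gives $\mathbb E[t(C_x)^2;\,x\notin\mathcal K]<\infty$.

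The last term in (4.2) does not depend on the state of $m$, so at the cost of a constant we may require $m$ to be closed. A cluster $D$ with $M\le|D|<2M$ then occurs as some $D_i$, $i\ge2$, for at most $\ell_M(D)$ choices of $m$. Consequently,
$$\mathbf E\sum_mP_m\le C\sum_M\ \mathbf E\sum_{\substack{D\text{ non-green}\\ M\le|D|<2M}}\big(|S(D)|+t(D)+\ell_M(D)\big)^3.$$
By (2.1), the expected number of clusters in the inner sum is at most $ne^{-hM}/M$. By Cauchy–Schwarz and (2.4), the right side is at most
$$C\sum_M(nM^2)^{1/2}\big(ne^{-hM}/M\big)^{1/2}=Cn\sum_MM^{1/2}e^{-hM/2}\le Cnh^{-1/2}.$$
Together with (4.1), this proves the proposition. ∎

## 5 The pivotal inequality

### 5.1 Fair coins

**Theorem 5.1.** *There are absolute constants $a<1/2$ and $K$ such that, for every environment at parameter $1/2$,*
$$k:=\mathbf E\#\{e\in F:\ e\text{ is pivotal}\}\le Kn^aN^{1-a}.$$

*Proof.* We will choose absolute constants $\delta\in(0,1/10]$, $\eta\in(0,1)$ and $a\in[0.45,0.5)$, in this order. Let $h_0,n_0$ be given by Proposition 3.1 for this $\eta$.

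If $n=0$ or $N=0$, then $k=0$. Fix the network and a number $\Theta\ge1$. Let $K_*$ be the supremum of $k/(n^aN^{1-a})$ over the environments with $0<n\le\Theta N$. Since $k\le n$, this supremum is finite. We will show that each such environment satisfies
$$\frac{k}{n^aN^{1-a}}\le\max(n_0,\,K_*/2).\tag{5.1}$$
This gives $K_*\le n_0$ for every $\Theta$, and proves the theorem.

If $n<n_0N$, then (5.1) follows from $k\le n$. Otherwise, take $h$ from Proposition 3.1 and put $\theta=\delta\sqrt h$.

Give the free switches independent uniform labels $U_f\in[0,1]$. Let $\omega^\sigma$ be obtained from $\omega$ by closing the free switches with $U_f\le\sigma$. This is a configuration with parameter $(1-\sigma)/2$.

**Step 1: passing to a smaller environment.** For $e\in F$, let $A_e$ be an event determined by the environment, the marks, and the configuration $\omega^\sigma\setminus\{e\}$ together with the labels of its free switches. We claim that
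$$\mathbf E\#\{e\in F:\ e\text{ pivotal},\ A_e\}\le K_*N^{1-a}\sigma^{a-1}\big(\mathbf E\#\{e\in F:\ A_e\}\big)^a.\tag{5.2}$$

Put $F'=\{e\in F:\ U_e\le\sigma,\ A_e\}$. This set is determined without looking at the state of any free switch whose label is at most $\sigma$. Declare $F'$ free, freeze all other switches in their states in $\omega$, and keep the terminals. Given this new environment, the switches of $F'$ are independent fair coins.

The label $U_e$ is independent of the pair consisting of $A_e$ and the pivotality of $e$. So the new environment has
$$n'=\sigma\,\mathbf E\#\{e\in F:A_e\}\le n,$$
and its value of $k$ is $\sigma$ times the left side of (5.2). The definition of $K_*$ now gives (5.2).

**Step 2: losing activity.** Say that an open free switch $f$ *kills $e$ at level $U_f$* if $e$ is active in $\omega^{U_f}\cup\{f\}$ but not in $\omega^{U_f}$. The *size* of this killing is the value of $b_e$ in $\omega^{U_f}\cup\{f\}$.

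A free pivotal switch is active in $\omega$. Hence either it is active in $\omega^\theta$, or it is killed at some level in $(0,\theta]$.

Let $\mathbb E^U$ denote expectation over the labels alone. For $\varphi\ge0$ and an interval $I\subseteq(0,\theta]$,
$$\mathbb E^U\sum_{\substack{\text{killings of }e\\\text{at levels in }I}}\varphi(\text{size})=\int_I\mathbb E^U\big[b_e(\omega^\sigma)\,\varphi(b_e(\omega^\sigma))\big]\,\frac{d\sigma}{1-\sigma}.\tag{5.3}$$
To see this, condition on $U_f=\sigma$. Then $\omega^\sigma\cup\{f\}$ has the law of $\omega^\sigma$ conditioned on $U_f>\sigma$. Summing over $f$ gives (5.3).

For $i\ge1$, put
$$\sigma_i=2^{-i}\theta,\qquad g_i=\frac{2^{i/2}}{10\theta}\ge1.$$
Call a killing at a level in $(\sigma_i,2\sigma_i]$ *small* if its size is at most $g_i$, and *large* otherwise. By (5.3), given everything except the labels, the probability that $e$ suffers a small killing is at most
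$$\sum_{i\ge1}2\sigma_ig_i=\frac15\sum_{i\ge1}2^{-i/2}<\frac12.$$
Pivotality does not depend on the labels. So the pivotals that suffer a small killing contribute at most $k/2$ to $k$.

Let $A_{e,i}$ be the event that $e$ suffers a large killing at a level in $(\sigma_i,2\sigma_i]$. It is admissible in Step 1 with $\sigma=\sigma_i$. For integers $b\ge0$ and for $g\ge1$, we have $b\,\mathbf 1\{b>g\}\le2b(b-1)/g$. Thus (5.3) and Proposition 4.1 give
$$\mathbf E\#\{e\in F:A_{e,i}\}\le C\,\frac{\sigma_i}{g_i}\,nh^{-1/2}\le C\,2^{-3i/2}\theta^2nh^{-1/2}.$$
By (5.2), the pivotals that suffer a large killing contribute at most
$$CK_*n^aN^{1-a}\,\theta^{3a-1}h^{-a/2}\sum_{i\ge1}2^{i(1-5a/2)}\ \le\ C_1K_*n^aN^{1-a}\,\delta^{1/3}h^{a-1/2}.$$
Here $C_1$ is absolute, because $1-5a/2\le-1/8$ and $3a-1\ge1/3$.

**Step 3: conclusion.** It remains to count the pivotals that are active in $\omega^\theta$. By (5.2) and Proposition 3.1, they contribute at most
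$$K_*N^{1-a}\theta^{a-1}(\eta n\sqrt h)^a\le K_*n^aN^{1-a}\,\delta^{-1}\eta^{1/3}h^{a-1/2}.$$
Adding the three contributions gives
$$k\le\frac k2+K_*n^aN^{1-a}\,h_0^{a-1/2}\big(C_1\delta^{1/3}+\delta^{-1}\eta^{1/3}\big).$$
Choose $\delta$ with $C_1\delta^{1/3}\le1/16$. Then choose $\eta$ with $\delta^{-1}\eta^{1/3}\le1/16$. This fixes $h_0$. Finally, choose $a$ so close to $1/2$ that $h_0^{a-1/2}\le2$. We obtain $k\le K_*n^aN^{1-a}/2$, which is (5.1). ∎

From now on, $a$ denotes this constant.

### 5.2 General parameters

*Proof of Theorem 1.4.* To represent a terminal $x$ by a private node, add the always-open switch $\{x\}$.

Make each $e\in F$ free with probability $2v_e$, independently, and otherwise freeze it in its more likely state. Freeze each $e\notin F$ in a random state, open with probability $p_e$. When the free switches are fair coins, the resulting configuration has the prescribed law.

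The pivotality of $e$ is independent of whether $e$ is free. Theorem 5.1 therefore gives
$$\sum_{e\in F}2v_e\,\mathbb P[e\text{ is pivotal}]\le K\Big(\sum_{e\in F}2v_e\Big)^a|T|^{1-a}.\qquad∎$$

The same construction applies to any environment at a parameter $p\in[\lambda,1-\lambda]$. It shows that Theorem 5.1 holds at that parameter, with $K$ replaced by a constant depending on $\lambda$.

## 6 Applications to dynamical percolation

### 6.1 The rate of losing activity

In this section there are no terminals, and switches have at most $\Delta$ nodes. Constants may depend on $\lambda$ and $\Delta$. Put $c=(1/2-a)/2$.

For active $e$, let $r_e$ count the closed free switches whose opening makes $e$ inactive. For other $e$, put $r_e=0$. Define
$$X_e=\mathbf 1\{e\text{ is active}\}+b_e+r_e.$$

**Lemma 6.1.** *For every $h\in(0,1]$,*
$$\mathbf E\#\{\text{active switches}\}\le Cnh^{1-a},\qquad\mathbf E\sum_{e\in F}X_e\le Cnh^{c}.\tag{6.1}$$
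*The same bounds hold for the random-cluster measure with parameters $p$ and $q\ge1$ on a finite graph with $n$ edges, with $C$ replaced by $Cq^2$.*

*Proof.* The first bound is Theorem 5.1 at parameter $p$, with the ghosts as terminals.

Next, $b_e\le\mathbf 1\{e\text{ active}\}\big(1+\sqrt{b_e(b_e-1)}\big)$. By Cauchy–Schwarz and Proposition 4.1,
$$\mathbf E\sum_eb_e\le Cnh^{1-a}+C(nh^{1-a})^{1/2}(nh^{-1/2})^{1/2}\le Cnh^c.$$

To bound $\mathbf E\sum r_e$, we may require $e$ to be closed, at the cost of a constant. If $f$ is counted by $r_e$, then $f$ meets every green cluster that meets $e$. Let $D$ be one of these clusters of smallest mass, and suppose $M\le|D|<2M$. Both $e$ and $f$ are counted by $\ell_M(D)$. Averaging over the marks gives
$$\mathbf E\sum_er_e\le C\sum_M\min(1,hM)\ \mathbf E\sum_{M\le|D|<2M}\ell_M(D)^2.\tag{6.2}$$

A free switch meeting two clusters of mass at least $M$ is active with probability at least $1/3$ when the marks have density $1/M$. Each switch meets at most $\Delta$ clusters. Using the first bound in (6.1), and then (2.4) with Cauchy–Schwarz, we obtain
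$$\mathbf E\sum_{M\le|D|<2M}\ell_M(D)\le CnM^{a-1},\qquad\mathbf E\sum_{M\le|D|<2M}\ell_M(D)^3\le CnM^{1/2}.$$
By Cauchy–Schwarz once more, the inner sum in (6.2) is at most $CnM^{-c}$. Summing over $M$ gives $Cnh^c$.

For the random-cluster measure, colour each cluster of the graph red independently with probability $1/q$. Given the set of red vertices, the configuration on the subgraph they induce is Bernoulli percolation with parameter $p$ [BGJ].

An edge $e$ is closed with conditional probability at least $1-p$, and $X_e$ does not depend on its state. So it suffices to sum over closed edges. With probability at least $q^{-2}$, both endpoints of such an edge are red. In that case its activity, $b_e$ and $r_e$ are the same when computed in the red subgraph. Apply (6.1) to that subgraph. ∎

### 6.2 Approximating the dynamics

We first define the process in case (c); see [Gr, Chapter 8] for background. Every edge has a rate one Poisson clock on $\mathbb R$, with a uniform variable attached to each ring. At a ring, the edge becomes open if this variable is less than a threshold, and closed otherwise. The threshold is $p$ if the endpoints are connected by other open edges, and $p/(p+q(1-p))$ if they are not.

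On a finite set $\Lambda$ of edges, with all other edges closed, these rules determine a stationary process $\eta^\Lambda$. Its marginal is the random-cluster measure on $\Lambda$. Since $q\ge1$, the process increases with $\Lambda$. The *free dynamics* $\omega$ is the increasing limit.

In case (b), let $\eta^\Lambda$ be the restriction of $\omega$ to a finite set $\Lambda$ of bits. In case (a), use the same clocks and uniform variables to construct dynamical percolation $\eta^{p'}$ with parameter $p'\in[p_c/2,p_c)$.

In all three cases, the approximating process $\eta$ has the following properties.

- We have $\eta_t\subseteq\omega_t$ for all $t$.
- On any fixed finite set of bits, $\eta$ and $\omega$ agree throughout $[0,1]$ with probability tending to one as the approximation improves. Indeed, only finitely many clocks ring there during this interval. In cases (b) and (c), monotonicity and quasi-transitivity make this uniform over translates far from the complement of $\Lambda$.
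- Almost surely, the clusters of $\eta_t$ near a given bit stay within a finite set throughout $[0,1]$. In case (a), this is because the bits that are open at some time during a sufficiently short interval form a subcritical percolation.

### 6.3 Proofs of the dynamical results

Let $B$ be a finite set of bits and let $\xi\subseteq B$. Write $\omega^{B,\xi}=(\omega\setminus B)\cup\xi$. Probabilities of events involving all times may be read as outer probabilities.

**Proposition 6.2.** *In each of the three cases, for all $B$, $\xi$, $e$ and all integers $L\ge1$,*
$$\mathbb P\big[\exists t\in[0,1]:\ \omega_t^{B,\xi}\in\mathcal A_L(e)\big]\le C_BL^{-c}.$$
*The constant depends only on $G$, $p$, $q$ and $|B|$.*

*Proof.* Take an approximating process $\eta$, with $B\cup\{e\}\subseteq\Lambda$ in cases (b) and (c). Independently, mark the bits with density $h=1/L$.

Suppose that $\eta$ and $\omega$ agree throughout $[0,1]$ on a ball around $e$ whose radius is large enough in terms of $L$. If $\omega_t^{B,\xi}\in\mathcal A_L(e)$, then also $\eta_t^{B,\xi}\in\mathcal A_L(e)$. Indeed, the ball contains a piece of size $L$ of each of the two clusters, and closing bits keeps these pieces separate. With probability at least $1/3$ over the marks, both pieces are green. Hence the probability in the proposition is at most
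$$\mathbb P[\eta\text{ and }\omega\text{ disagree on the ball}]+3\,\mathbb P\big[\exists t\in[0,1]:\ e\text{ is active in }\eta_t^{B,\xi}\big].\tag{6.3}$$

Only finitely many rings can affect the activity of $e$ during $[0,1]$. If $e$ is active at some time, then either it is active at time $1$, or it loses its activity at one of these rings. The rate of such a loss is at most $b_e+r_e$. By stationarity, the last probability in (6.3) is therefore at most
$$\mathbb E\big[X_e(\eta_0^{B,\xi})\big]\le C_B\,\mathbb E\big[X_e(\eta_0)\big].$$
The inequality holds because each bit takes each state with conditional probability bounded below.

In case (a), apply Lemma 6.1 in the periodic setting, with all switches free and parameter $p'$. It gives $\mathbb EX_e\le Ch^c$, since every orbit has positive weight. Now let $p'\uparrow p_c$.

In cases (b) and (c), fix a large $r$. By amenability, we can choose $\Lambda$ so that at least $c_G|\Lambda|$ translates of $e$ lie at distance greater than $r$ from its complement. Here $c_G>0$ does not depend on $r$. By Lemma 6.1 in the finite setting, one of these translates satisfies $\mathbb EX_e\le Ch^c$. The probability to be bounded is unchanged when $e$, $B$ and $\xi$ are moved together by an automorphism. Apply (6.3) to this translate, and let $r\to\infty$. ∎

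*Proof of Theorem 1.3.* The second bound is Proposition 6.2 with $B=\emptyset$. For the first, use the same approximation at the single time $0$, together with the first bound in (6.1). The resulting exponent is $1-a\ge1/2+c$. ∎

*Proof of Theorem 1.1.* Let $L\to\infty$ in Proposition 6.2, and take a countable union over $B$, $\xi$, $e$ and unit time intervals. Almost surely, there is no choice of $t,B,\xi,e$ for which $e$ meets two distinct infinite clusters of $\omega_t^{B,\xi}\setminus\{e\}$.

Suppose that $\omega_t\setminus B_0$ has two infinite clusters, for some finite $B_0$. Choose a finite connected set of switches $B\supseteq B_0$ that meets both of them. By local finiteness, at least two infinite clusters of $\omega_t\setminus B$ meet the nodes of $B$.

Open the switches of $B$ one at a time. At the end, all nodes of $B$ lie in a single cluster. So at some step a switch merges two infinite clusters, contrary to the first paragraph. ∎

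*Proof of Corollary 1.2.* Fix $t$. If $x\leftrightarrow y$ in $\omega_t$, a finite open path certifies this. Otherwise, by Theorem 1.1, one of the two clusters is finite, and finitely many bits certify that $x$ and $y$ are not connected. In either case, the indicator is constant on an interval to the right of $t$.

No two clocks ring simultaneously, so $\omega_{t-}$ differs from $\omega_t$ in at most one bit. By Theorem 1.1, it too has at most one infinite cluster. The same argument shows that the indicator is constant on an interval to the left of $t$. Compactness finishes the proof. ∎

## 7 Applications to noise sensitivity

In this section, constants depend only on $p$. Define $\gamma\in(0,1)$ by $1/(1-a)=2-3\gamma$.

If flipping $e$ changes a connection function, then $e$ is pivotal for its terminals. Theorem 1.4 with $F=J_\delta$ gives $\delta|J_\delta|\le C|J_\delta|^aN^{1-a}$, that is,
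$$|J_\delta|\le CN\delta^{-2+3\gamma}.\tag{7.1}$$
Grouping the influences dyadically, we deduce
$$\sum_{e\notin J_\delta}I_e^{2-\gamma}\le CN\delta^{2\gamma},\qquad\sum_eI_e^{2-\gamma}\le CN.\tag{7.2}$$

*Proof of Theorem 1.5.* The bound on $|J_\delta|$ follows from (7.1).

Let $T_\rho$ multiply the Fourier coefficient of each set $S$ by $\rho^{|S|}$. Put $s=2/(2-\gamma)\in(1,2)$. By hypercontractivity [OD, Chapter 10], there is $\rho=\rho(p,s)\in(0,1)$ such that $\|T_\rho g\|_2\le\|g\|_s$ for every function $g$ of the bits.

Apply this to $D_ef=f(\omega\cup\{e\})-f(\omega\setminus\{e\})$. We get
$$\sum_{S\ni e}\rho^{2(|S|-1)}\hat f(S)^2=p(1-p)\|T_\rho D_ef\|_2^2\le4p(1-p)\,I_e^{2-\gamma}.$$
Summing over $e\notin J_\delta$ and using (7.2) gives
$$\mathbb P\big[|\mathscr S|\le k,\ \mathscr S\not\subseteq J_\delta\big]\le C\rho^{-2k}N\delta^{2\gamma}.\qquad∎$$

*Proof of Corollary 1.6.* If $\max_eI_e\to0$, apply Theorem 1.5 with $\delta\to0$ chosen so that $J_\delta$ is empty. Conversely, an increasing function satisfies $\hat f(\{e\})^2=4p(1-p)I_e^2$. So noise sensitivity forces $\max_eI_e\to0$. ∎

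*Proof of Theorem 1.7.* Take $R$ independent of $\mathscr S$. The middle term in the theorem equals $\mathbb P[|\mathscr S\cap R|=1]$.

Fixing the bits outside $R$ turns $f$ into an increasing connection function of the bits in $R$, with at most $N$ terminals. Let $I_e^R$ be its influences. By the restriction identity of [LMN] (see also [GPS, Lemma 2.1]), the probability of $\mathscr S\cap R=\{e\}$ given $R$ is the mean square of the coefficient of $\{e\}$ in the restricted function. This identity is Parseval's formula in the bits outside $R$, and so holds for every $p$. Therefore
$$\mathbb P[|\mathscr S\cap R|=1]=4p(1-p)\,\mathbb E\sum_{e\in R}(I_e^R)^2.$$
The sum is at least $(I^*_\epsilon)^2$. By (7.2), applied to the restricted function, it is at most $CN(I^*_\epsilon)^\gamma$. ∎

## 8 Some open problems

1. Does critical dynamical percolation on $\mathbb Z^3$ have exceptional times with an infinite cluster?

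2. Is the noise threshold for crossing a cube in $\mathbb Z^3$ the reciprocal of the expected number of pivotals, as it is in the plane? Theorem 1.7 relates each scale of the spectrum to the largest conditional influence, which we cannot estimate sharply.

3. What is the best exponent in Theorem 1.4? Our proof gives a value extremely close to $1/2$. Crossings of the triangular lattice have $R^{3/4+o(1)}$ pivotals on average among order $R^2$ sites [SW, GPS], so the exponent is at least $3/8$.

4. The Burton–Keane theorem needs only invariance and finite energy. Does uniqueness hold at all times on $\mathbb Z^d$ for every stationary, translation-invariant spin-flip dynamics whose rates are bounded above and below?
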